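\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsfonts,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title[Gradings and irrationality of moduli spaces]
{Gradings of matrix algebras and irrationality of moduli spaces of projective bundles of every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $r\ge 2$, odd or even, no component of the moduli space of $\PGL_r$-bundles on a very general complex curve of genus at least $7$ is stably rational. Moreover, the degree of any unirational parametrization of a component is divisible by $r$. The same is proved for every curve with a certain type of bad reduction, which gives examples over number fields and in positive characteristic. The obstruction is an unramified class of degree five. It is evaluated on a bundle defined by means of gradings of the matrix algebra.
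\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{S:intro}

The rationality problem for moduli of bundles on a curve goes back to the parametrization of vector bundles by A.N.~Tyurin \cite{Ty}. Let $C$ be a smooth projective curve of genus $g\ge2$, and let $SU_C(r,d)$ be the moduli space of semistable bundles of rank $r$ with a fixed determinant of degree $d$. A.~King and A.~Schofield \cite{KS} proved that $SU_C(r,d)$ is rational if $r$ and $d$ are coprime. Some moduli spaces of symplectic bundles are rational as well \cite{BH}.

The moduli space of $\PGL_r$-bundles has components $M^d$, $d\in\Z/r$. The variety $M^d$ is the quotient of $SU_C(r,d)$ by the $r$-torsion of the Jacobian, and it is unirational. I.~Biswas, A.~Hogadi and Y.~Holla \cite{BHH} approached its rationality through the Brauer group of a desingularization, and showed that this obstruction vanishes. As far as we know, no answer to the rationality question for $M^d$ has been published for $g\ge 3$.

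Here we answer it in the negative for all $r\ge2$, all $d$, and a very general curve of any genus $g\ge7$. We prove that $M^d$ is not retract rational, hence not stably rational, and that every generically finite dominant rational map from a projective space to $M^d$ has degree divisible by $r$. What we need from $C$ is a stable reduction of a prescribed shape, so the result also holds for a Zariski dense set of curves over $\overline\Q$. We obtain nothing for $g\le 6$, and nothing for $SU_C(r,d)$ itself.

Our construction of bundles has a parallel in the work of O.K.~Sheinman \cite{Sh}. Following an observation of E.B.~Vinberg, he replaced the Tyurin parameters of a Lax operator \cite{Kr} by a $\Z$-grading of the Lie algebra, which prescribes the subspace containing each Laurent coefficient at a marked point. We impose conditions of this kind at the nodes of a degenerate curve, with the principal grading of $\mathfrak{gl}(r)$ reduced modulo $r$. Over a non-closed field $\kappa$ the reduced grading has forms labelled by elements of $\kappa^*$, and our obstruction is a cup product involving these labels. One further point, with exactly the conditions of \cite{Sh}, allows us to reach every component $M^d$.

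The obstruction lies in the unramified cohomology of J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren \cite{CTO}, taken after an extension of the ground field as in \cite{Me,Vo}. We multiply three tautological classes of degree one by two constant classes. The constants come from rational points of $C$ over the larger field, and evaluation at these points shows that they annihilate all residues. For the first constant this amounts to adjoining points of twisted Fermat curves of degree $r$.

Several other ingredients are borrowed. Products with classes of an auxiliary curve, detected by degeneration, were used in \cite{BO,CT}. The finite group of Section~\ref{S:bundles} is of the kind introduced by D.~Saltman \cite{Sa}. Lemma~\ref{L:nonzero} rests on the relation between negligible classes and cycles of codimension two, used by E.~Peyre \cite{Pe}. Our dual graph was suggested by the quad $2$-cycles of \cite{HNT}.

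In Section~\ref{S:class} we define the class and prove that it is unramified (Theorem~\ref{T:unram}). In Section~\ref{S:bundles} we construct bundles on which it has order $r$ (Theorem~\ref{T:exist}). Section~\ref{S:rat} contains the main result, Theorem~\ref{T:main}, and the examples.

\section{The unramified class}\label{S:class}

Let $k$ be an algebraically closed field of characteristic not dividing $r$, and $C$ a smooth connected projective curve of genus $g\ge3$ over $k$. We fix a primitive $r$-th root of unity $\zeta$ and identify $\mu_r$ with $\Z/r$. We write $H^i(Y)$ for \'etale cohomology with coefficients in $\Z/r$, and omit the sign of the cup product.

For a field $L$ containing $\zeta$, the class of $f\in L^*$ in $H^1(L)=L^*/L^{*r}$ is denoted by $(f)$. The group $H^2(L)$ is the $r$-torsion of the Brauer group. We choose signs so that $(f)(f')$ is the class of the algebra with generators $\bi,\bj$ and relations $\bi^r=f$, $\bj^r=f'$, $\bi\bj=\zeta\bj\bi$. We use three standard facts; see \cite{GS} for the first two and \cite[Theorem 5.15]{JW} for the third.
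\begin{itemize}
\item[(a)] One has $(f)(1-f)=0$. If $-1$ is an $r$-th power, then $(f)(f)=0$. A class in $H^2(L)$ is split by the algebra $L[T]/(T^r-f)$ if and only if it belongs to $(f)H^1(L)$.
\item[(b)] Let $L$ be complete for a discrete valuation, with ring of integers $O$, uniformizer $\pi$, and residue field $\kappa$ of characteristic not dividing $r$. Then $H^i(O)=H^i(\kappa)$ and
\[
 H^i(L)=H^i(\kappa)\oplus(\pi)H^{i-1}(\kappa).
\]
The component in $H^{i-1}(\kappa)$ is called the residue.
\item[(c)] In the situation of (b), let $\bar w\in H^2(\kappa)$, and let $\chi\in H^1(\kappa)$ define a cyclic extension $\kappa'$ of degree $n$. Then the index of $\bar w+(\pi)\chi$ is $n$ times the index of $\bar w$ over $\kappa'$.
\end{itemize}
For a field extension $L/F$, the group $H^i_{\nr}(L/F)\subset H^i(L)$ consists of the classes with zero residue at all discrete valuations of $L$ trivial on $F$.

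By a \emph{bundle} we mean a $\PGL_r$-bundle or, equivalently, an Azumaya algebra of degree $r$. On a smooth projective curve over an algebraically closed field, such an algebra is the endomorphism algebra of a vector bundle. The degree of the latter modulo $r$ is the \emph{topological type} $d$. Bundles of type $d$ form a smooth irreducible stack $\mathcal B^d$. The stable bundles without automorphisms form a variety $M^\circ$, which is open and dense both in $\mathcal B^d$ and in $M^d$.

Let $\Lambda$ be the dual of the free $\Z/r$-module $H^1(C)$. Let $Y$ be a connected $k$-scheme and $P$ a bundle on $C\times Y$. The obstruction to lifting $P$ to $\mathrm{SL}_r$ is a class $w\in H^2(C\times Y)$, which maps to the Brauer class of $P$. By the K\"unneth formula,
\[
 w=\beta+x+w',\qquad \beta\in H^2(Y),\quad x\in H^1(Y)\otimes H^1(C),\quad w'\in H^2(C).
\]
We regard $x$ as a homomorphism $\Lambda\to H^1(Y)$. The term $w'$ is the class of a line bundle, so it vanishes over any field.

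Let $F\supset k$ be a field and $\xi\in H^1(F)$. Denote by $\Sigma(\xi)$ the set of those $\sigma\in\Lambda$ for which there is a point $z\in C(F)$ with
\[
 z^*c=c(\sigma)\,\xi\qquad\text{for all } c\in H^1(C).
\]
Points of $C(k)$ give $\sigma=0$. If $P$ is defined over a field containing $F$, the Brauer class of its fibre at such a point $z$ is
\begin{equation}\label{E:value}
 z^*w=\beta+x(\sigma)\,\xi .
\end{equation}

\begin{definition}\label{D:adm}
Let $\xi,\eta\in H^1(F)$. A triple $\gamma_1,\gamma_2,\gamma_3\in\Lambda$ is \emph{admissible} if for every $c\in H^1(C)$ the contraction $\iota_c(\gamma_1\wedge\gamma_2\wedge\gamma_3)$ can be written as $\gamma\wedge\gamma'$, where
\begin{itemize}
\item[(i)] $\gamma$ is a linear combination of elements $\sigma\in\Sigma(\xi)$, each of which satisfies $c(\sigma)=0$;
\item[(ii)] $\gamma'$ is a linear combination of elements of $\Sigma(\eta)$, and $c(\gamma')=0$.
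\end{itemize}
\end{definition}

Given these data, for an $F$-scheme $Y$ and a bundle $P$ on $C\times Y$ we put
\begin{equation}\label{E:omega}
 \omega(P)=x(\gamma_1)\,x(\gamma_2)\,x(\gamma_3)\,\xi\,\eta\ \in H^5(Y).
\end{equation}

\begin{theorem}\label{T:unram}
Let the triple $\gamma_1,\gamma_2,\gamma_3$ be admissible.
\begin{itemize}
\item[$1^\circ$] For every field $L\supset F$ and every bundle $P$ on $C_L$, the class $\omega(P)$ belongs to $H^5_{\nr}(L/F)$.
\item[$2^\circ$] If $\omega(P)$ has order $r$ for some bundle $P$ of type $d$ on $C_F$, then the group $H^5_{\nr}(F(M^d)/F)/H^5(F)$ has an element of order $r$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:unram}{[\,$1^\circ$]}]
Take a discrete valuation of $L$ trivial on $F$, with uniformizer $\pi$ and residue field $\kappa\supset F$. We may assume that $L$ is complete. By (b),
\[
 \beta=\bar\beta+(\pi)u_0,\qquad x(\sigma)=\bar x(\sigma)+c_0(\sigma)(\pi),
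\]
where $\bar\beta\in H^2(\kappa)$, $u_0\in H^1(\kappa)$, $\bar x\in H^1(\kappa)\otimes H^1(C)$ and $c_0\in H^1(C)$. Put
\[
 \bar w=\bar\beta+\bar x\in H^2(C_\kappa),\qquad \chi_0=u_0+c_0\in H^1(C_\kappa).
\]
Let $n$ be the order of $\chi_0$. Then $n$ kills both $u_0$ and $c_0$. The reductions modulo $n$ on $H^1(\kappa)$ and $H^1(C)$ are surjective, so we can write
\[
 u_0=\frac rn\,u,\qquad c_0=\frac rn\,c,\qquad u\in H^1(\kappa),\ c\in H^1(C).
\]
Choose $\gamma,\gamma'$ for this $c$ as in Definition~\ref{D:adm}. Classes of degree one over $L$ and $\kappa$ anticommute and have square zero. Hence the residue of $\omega(P)$ is
\[
 \frac rn\;\bar x(\gamma)\,\bar x(\gamma')\,\xi\,\eta .
\]
Multiplication by $r/n$ on $\Z/r$ factors through $\Z/n$. It is therefore enough to prove that
\begin{equation}\label{E:goal}
 \bar x(\gamma)\,\bar x(\gamma')\,\xi\,\eta=0\quad\text{in } H^4(\kappa,\Z/n).
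\end{equation}

The valuation extends to $L(C)$ with the same uniformizer and with residue field $\kappa(C)$. Over the completion of $L(C)$ we have $w=\bar w+(\pi)\chi_0$. This class is represented by an algebra of degree $r$. Let $\widetilde C\to C_\kappa$ be the connected \'etale cyclic cover of degree $n$ defined by $\chi_0$. By (c), the index of $\bar w$ over the function field of $\widetilde C$ divides $r/n$. Thus the Brauer class $(r/n)\bar w$ vanishes over this field, and hence on the regular curve $\widetilde C$.

From now on we reduce all classes modulo $n$. The Brauer class of the reduction of $\bar w$ is the class $(r/n)\bar w$ just considered, and $\widetilde C$ is the $\Z/n$-torsor with class $\chi=u+c$. For every $z\in C(\kappa)$ the fibre of $\widetilde C$ over $z$ splits $z^*\bar w$. By (a), applied with $n$ in place of $r$,
\begin{equation}\label{E:key}
 z^*\bar w\in (z^*\chi)\,H^1(\kappa,\Z/n).
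\end{equation}
We apply \eqref{E:key} to three kinds of points.

For $z\in C(k)$ it gives $\bar\beta\in uH^1(\kappa,\Z/n)$. In particular, $u\bar\beta=0$.

Let $z$ correspond to $\sigma\in\Sigma(\xi)$ with $c(\sigma)=0$. Then $z^*\chi=u$ and $z^*\bar w=\bar\beta+\bar x(\sigma)\xi$, so $\bar x(\sigma)\xi$ is a multiple of $u$. By condition (i),
\begin{equation}\label{E:first}
 \bar x(\gamma)\,\xi\in u\,H^1(\kappa,\Z/n).
\end{equation}

Finally, let $z$ correspond to any $\sigma\in\Sigma(\eta)$. Multiplying \eqref{E:key} by $z^*\chi$, we obtain
\[
 0=\bigl(u+c(\sigma)\eta\bigr)\bigl(\bar\beta+\bar x(\sigma)\eta\bigr)
  =u\,\bar x(\sigma)\,\eta+c(\sigma)\,\eta\,\bar\beta .
\]
The right-hand side is linear in $\sigma$. By condition (ii),
\begin{equation}\label{E:second}
 u\,\bar x(\gamma')\,\eta=0 .
\end{equation}
Relations \eqref{E:first} and \eqref{E:second} imply \eqref{E:goal}.
\end{proof}

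\begin{proof}[Proof of Theorem~\ref{T:unram}{[\,$2^\circ$]}]
Let $\omega_M$ be the class \eqref{E:omega} of the universal bundle at the generic point of $M^\circ_F$. It is unramified by $1^\circ$. Suppose that $j\omega_M=\omega_0$ for an integer $j$ and a class $\omega_0\in H^5(F)$.

Let $P'$ be any bundle of type $d$ on $C_F$. There is a smooth morphism $Y\to\mathcal B^d_F$ from a connected scheme such that $P'$ lifts to an $F$-point of $Y$ \cite[Th\'eor\`eme 6.3]{LMB}. The class $j\omega-\omega_0\in H^5(Y)$ of the corresponding family vanishes at the generic point of $Y$. On a regular scheme such a class vanishes at every point: one applies (b) along a chain of regular subschemes of the local scheme at that point. Hence $j\omega(P')=\omega_0$.

If $P'$ is defined over $k$, then $x=0$, so $\omega_0=0$. Taking $P'=P$, we conclude that $r$ divides $j$.
\end{proof}

\section{Bundles given by gradings}\label{S:bundles}

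\begin{definition}\label{D:special}
A stable curve is \emph{special} if it is the union of two parts. The first consists of ten projective lines with the dual graph shown in Figure~\ref{F:graph}. The second is a connected curve $D$ which has a non-separating node and meets the first part at a single point.

We say that $C$ has \emph{special reduction} if the following holds. There is a complete discrete valuation ring $R$ whose residue field $k_0$ is algebraically closed of characteristic not dividing $r$. The field $k$ is an algebraic closure of its fraction field $K$, and $C$ is the geometric generic fibre of a stable curve over $R$ whose closed fibre is special.
\end{definition}

\begin{figure}[h]
\begin{picture}(220,90)(-20,-15)
\put(0,45){\circle*{4}}\put(0,15){\circle*{4}}
\put(180,45){\circle*{4}}\put(180,15){\circle*{4}}
\multiput(60,0)(0,30){3}{\circle*{4}}
\multiput(120,0)(0,30){3}{\circle*{4}}
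\multiput(60,0)(0,30){3}{\line(1,0){60}}
\put(0,45){\line(4,1){60}}\put(0,45){\line(4,-1){60}}\put(0,45){\line(4,-3){60}}
\put(0,15){\line(4,3){60}}\put(0,15){\line(4,1){60}}\put(0,15){\line(4,-1){60}}
\put(180,45){\line(-4,1){60}}\put(180,45){\line(-4,-1){60}}\put(180,45){\line(-4,-3){60}}
\put(180,15){\line(-4,3){60}}\put(180,15){\line(-4,1){60}}\put(180,15){\line(-4,-1){60}}
\put(-19,42){$E_a$}\put(-19,12){$E_b$}
\put(185,42){$E'_a$}\put(185,12){$E'_b$}
\put(62,65){$E_1$}\put(62,35){$E_2$}\put(62,5){$E_3$}
\put(104,65){$E'_1$}\put(104,35){$E'_2$}\put(104,5){$E'_3$}
\end{picture}
\caption{The dual graph of the ten lines}\label{F:graph}
\end{figure}

The graph has first Betti number $6$. Special curves exist in every genus $g\ge7$: one can take for $D$ an irreducible rational curve with $g-6$ nodes. This section is devoted to the following theorem.

\begin{theorem}\label{T:exist}
Let $C$ have special reduction. There are a field $F\supset k$, classes $\xi,\eta\in H^1(F)$, and a triple $\gamma_1,\gamma_2,\gamma_3\in\Lambda$ such that
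\begin{itemize}
\item[$1^\circ$] the triple is admissible;
\item[$2^\circ$] for every $d\in\Z/r$ there is a bundle $P$ of type $d$ on $C_F$ for which $\omega(P)$ has order $r$.
\end{itemize}
\end{theorem}

We first define the data, and then prove the two assertions.

\medskip
\emph{The triple.} After a finite extension of $K$, the stable model of $C$ is the coarse space of a twisted curve $\CC$ with stabilizer $\mu_r$ at every node \cite{AV,Ol}. Near a node, $\CC$ is the quotient stack of $\{ss'=t\}$, $t\in R$, by the action $(s,s')\mapsto(\zeta s,\zeta^{-1}s')$. Elsewhere it coincides with the stable model. Let $\CC_0$ be its closed fibre.

By \cite[\S3]{Ch}, the restriction maps
\[
 H^1(\CC_0)\longleftarrow H^1(\CC)\longrightarrow H^1(C)
\]
are isomorphisms. Moreover, the collections of residues of classes in $H^1(\CC_0)$ at the nodes are exactly the $1$-cycles of the dual graph with coefficients in $\Z/r$. Thus the residue on a branch of a node defines an element of $\Lambda$. The two branches of a node give opposite elements, the branches on one component sum to zero, and a separating node gives zero.

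Let $a_i\in\Lambda$ correspond to the branch of $E_a$ at $E_a\cap E_i$, and $b_i$ to the branch of $E_b$ at $E_b\cap E_i$. Let $\ell$ correspond to a branch of a non-separating node of $D$. We put
\[
 (\gamma_1,\gamma_2,\gamma_3)=(a_1,b_2,\ell).
\]

Let $V$ be the lattice of rank $4$ generated by symbols $a_i,b_i$ ($i=1,2,3$) subject to $\sum a_i=\sum b_i=0$. It maps to $\Lambda$. The lines $E_a,E_b,E_1,E_2,E_3$ give five planes in $V$, with bivectors
\begin{equation}\label{E:five}
 a_1\wedge a_2,\quad b_1\wedge b_2,\quad a_1\wedge b_1,\quad a_2\wedge b_2,\quad a_3\wedge b_3 .
\end{equation}
Modulo the first four, the last one equals $a_1\wedge b_2+a_2\wedge b_1$. Hence they span the kernel of the map $\Omega:\bigwedge^2V\to\Z$ which vanishes on the first four and satisfies
\[
 \Omega(a_1\wedge b_2)=1,\qquad \Omega(a_2\wedge b_1)=-1 .
\]
Note that $\Omega$ is a unimodular symplectic form on $V$.

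\medskip
\emph{The field.} Regard the elements of $V$ as characters of the group $H=\mathrm{Hom}(V,\Z/r)$. Let $G$ be the central extension of $H$ by $(\Z/r)^5$ defined by the five cup products corresponding to \eqref{E:five}. Choose a representation $\mathbb A$ of $G$ over $k_0$ such that the open set $\mathbb A^\circ$ where $G$ acts freely has complement of codimension at least $3$. Put $U=\mathbb A^\circ/G$.

The characters $a_i,b_i$ define classes $(A_i),(B_i)\in H^1(k_0(U))$. We choose the functions so that $A_1A_2A_3=B_1B_2B_3=1$. By the definition of $G$,
\begin{equation}\label{E:split}
 (A_1)(A_2)=(B_1)(B_2)=(A_i)(B_i)=0,\qquad i=1,2,3 .
\end{equation}

Next, let $\tau$ be a variable. Choose $\lambda_{mn}\in k_0^*$, $1\le m,n\le r$, so that the polynomials $1-\lambda_{mn}\tau^m$ are pairwise coprime. Let $F_0$ be obtained from $k_0(\tau)$ by adjoining the $r$-th roots of all the functions $(1-\lambda_{mn}\tau^m)/\tau^n$, and put $\xi=(\tau)\in H^1(F_0)$. Each of these functions has a zero of multiplicity prime to $r$ at which $\tau$ and all the other functions are units. By Kummer theory, $\xi$ has order $r$. The elements $z_{mn}=\lambda_{mn}\tau^m$ satisfy
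\begin{equation}\label{E:fermat}
 (z_{mn})=m\xi,\qquad (1-z_{mn})=n\xi .
\end{equation}

Finally, with two more variables $y,\tau'$, we put
\[
 \kappa=F_0(U)((y))((\tau')),\qquad \eta=(\tau').
\]
Let $O\supset R$ be a complete discrete valuation ring with the same uniformizer and with residue field $\kappa$. Define
\[
 F=\mathrm{Frac}(O)\otimes_Kk .
\]
Every finite extension of $K$ is given by an Eisenstein polynomial, which remains Eisenstein over $O$. So $F$ is a field, and it is a union of complete discretely valued fields with residue field $\kappa$. By (b), the map $H^*(\kappa)=H^*(O)\to H^*(F)$ is injective. We use it to regard $\xi$, $\eta$ and other classes over $\kappa$ as classes over $F$.

Every $\kappa$-point $z_0$ of the smooth locus of $\CC_0$ lifts to an $O$-point of $\CC$, and so gives a point $z\in C(F)$. Any cohomology class on $\CC_O$ takes the same value at $z$ and at $z_0$.

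\begin{proof}[Proof of Theorem~\ref{T:exist}{[\,$1^\circ$]}]
On any of the ten lines choose a coordinate $z$ for which the three non-separating nodes are $0,1,\infty$. Let $\sigma_0,\sigma_1\in\Lambda$ correspond to the branches at $0$ and $1$. Away from the nodes, a class $c\in H^1(\CC_0)$ restricts on this line to
\[
 c(\sigma_0)(z)+c(\sigma_1)(1-z).
\]
By \eqref{E:fermat}, its value at $z_{mn}$ is $c(m\sigma_0+n\sigma_1)\xi$. Thus $\Sigma(\xi)$ contains the images of all five planes \eqref{E:five}.

Next, take any branch of a node, with associated element $\sigma\in\Lambda$. Setting a local coordinate of the coarse curve on this branch equal to $\tau'$ defines a $k_0((\tau'))$-point $z_\sigma$. The value of $c$ at $z_\sigma$ is $c(\sigma)\eta$. Therefore $a_1,b_2,\ell\in\Sigma(\eta)$.

Now fix $c\in H^1(C)$. The induced map $V\to\Z/r$ is the reduction of an integer multiple of a primitive linear form $\varphi:V\to\Z$. Choose a symplectic basis $e_1,f_1,e_2,f_2$ of $V$ in which $\varphi$ is the coefficient of $e_1$. The bivectors
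\[
 e_1\wedge e_2,\qquad e_1\wedge f_2,\qquad e_1\wedge f_1-e_2\wedge f_2
\]
lie in $\ker\Omega$. Their contractions with $\varphi$ are $e_2,f_2,f_1$, which span $\ker\varphi$. Hence $\ker\varphi$ is spanned by the contractions of $\varphi$ with the five bivectors \eqref{E:five}. Each of these contractions lies in the corresponding plane and is killed by $c$. It follows that every element of $\ker\varphi$ satisfies condition (i) of Definition~\ref{D:adm}.

Choose a primitive vector $\gamma\in\Z a_1+\Z b_2$ with $\varphi(\gamma)=0$, and a vector $\delta\in\Z a_1+\Z b_2$ with $\gamma\wedge\delta=a_1\wedge b_2$. Then
\[
 \iota_c(a_1\wedge b_2\wedge\ell)=\gamma\wedge\gamma',\qquad \gamma'=c(\ell)\,\delta-c(\delta)\,\ell ,
\]
and $\gamma'$ satisfies condition (ii).
\end{proof}

For the second assertion we need a lemma.

\begin{lemma}\label{L:nonzero}
The class $(A_1)(B_2)\,\xi\in H^3(F_0(U))$ has order $r$.
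\end{lemma}

\begin{proof}
Put $\Z_r=\prod_{p\mid r}\Z_p$, and let $\mathrm b:H^i(-)\to H^{i+1}(-,\Z_r)$ be the Bockstein map. Fix $0<j<r$, and let $\alpha\in H^2(U)$ be $j$ times the cup product of the characters $a_1$ and $b_2$.

We have $H^2(H,\Q/\Z)=\bigwedge^2(V/rV)$. By the Hochschild--Serre sequence, the kernel of the inflation to $G$ is spanned by \eqref{E:five}. Since $\Omega(a_1\wedge b_2)=1$, the image of $j\,a_1\wedge b_2$ in
\[
 H^2(G,\Q/\Z)=H^3(G,\Z_r)=H^3(U,\Z_r)
\]
is not zero. The last equality holds because $\mathbb A^\circ$ has no cohomology in degrees $1,\dots,4$. Thus $\mathrm b(\alpha)\ne0$.

Let $S$ be a smooth affine curve over $k_0$ with function field $F_0$ on which $\tau$ is a unit. The $\Z_r$-module $H^1(S,\Z_r)$ is free, and $H^i(S,\Z_r)=0$ for $i\ge2$. So
\begin{equation}\label{E:kunneth}
 H^4(U\times S,\Z_r)=H^4(U,\Z_r)\ \oplus\ H^3(U,\Z_r)\otimes H^1(S,\Z_r).
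\end{equation}
As $\xi$ has order $r$, it lifts to a generator $\tilde\xi$ of a free direct summand of $H^1(S,\Z_r)$. Hence $\mathrm b(\alpha\xi)=\mathrm b(\alpha)\otimes\tilde\xi$ is a non-zero element of the second summand of \eqref{E:kunneth}.

Suppose that $\alpha\xi$ vanishes at the generic point of $U\times S$. Then it is supported on a divisor. Outside a closed subset $Z$ of codimension at least $2$, it is the Gysin image of a class of degree one on a smooth divisor. After enlarging $Z$, that class is the Kummer class of a unit, and therefore lifts to $\Z_r$-coefficients. So $\mathrm b(\alpha\xi)$ vanishes outside $Z$. By purity it is a $\Z_r$-linear combination of the classes $[Z_i]=-c_2(\mathcal O_{Z_i})$ of the components of $Z$ of codimension $2$.

By localization and homotopy invariance in equivariant $K$-theory \cite{Th}, the group $K_0(U\times S)$ is a quotient of
\[
 K_0^G(\mathbb A\times S)=K_0^G(S)=\mathrm{Rep}(G)\otimes K_0(S).
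\]
The Chern classes of vector bundles on $S$ vanish in cohomology. Therefore all Chern classes on $U\times S$ come from $U$, and $\mathrm b(\alpha\xi)$ lies in the first summand of \eqref{E:kunneth}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exist}{[\,$2^\circ$]}]
We construct a bundle on $\CC_0\otimes\kappa$, lift it to $C_F$, and adjust its type.

\smallskip
\emph{The local condition.} Let $\g=\Mat_r(\kappa)$. For $X\in\kappa^*$ take a matrix $J$ with minimal polynomial $T^r-X$; it is unique up to conjugation. Put
\[
 \g=\bigoplus_{q\in\Z/r}\g_q,\qquad \g_q=\{L\in\g\mid JLJ^{-1}=\zeta^qL\}.
\]
Over $\kappa(X^{1/r})$ this is the reduction modulo $r$ of the $\Z$-grading in which all simple roots have degree $1$. We say that a bundle has \emph{label} $X$ on a branch with orbifold coordinate $s$ if its $\mu_r$-invariant sections there are the series
\begin{equation}\label{E:expan}
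 L(s)=\sum_{q\ge0}L_qs^q,\qquad L_q\in\g_q .
\end{equation}
Replacing $J$ by $J^{-1}$ reverses the degrees and inverts the label. Since $\mu_r$ acts with opposite weights on the two branches of a node, bundles with labels $X$ and $X^{-1}$ have $\mu_r$-equivariantly isomorphic fibres at the node. Hence they can be glued.

\smallskip
\emph{The lines.} Let $X_0X_1X_\infty=1$ and $(X_0)(X_1)=0$. Then $\g$ is generated by matrices $\bi,\bj$ with
\[
 \bi^r=X_0,\qquad \bj^r=X_1,\qquad \bi\bj=\zeta\bj\bi .
\]
The line with orbifold points of order $r$ at $0,1,\infty$ is the quotient by $\mu_r^2$ of the Fermat curve $s_0^r=z$, $s_1^r=1-z$. Take the sheaf of $\g$-valued functions on the Fermat curve. Let $\mu_r^2$ act on $\g$ so that $\bi s_1^{-1}$ and $\bj s_0$ are invariant. This defines a bundle on the orbifold line.

The invariant section $\bi^m\bj^ns_0^ns_1^{-m}$ has orders $n$, $-m$, $m-n$ over $0$, $1$, $\infty$, respectively. Conjugation by $\bi$, $\bj$, $(\bi\bj)^{-1}$ multiplies $\bi^m\bj^n$ by $\zeta^n$, $\zeta^{-m}$, $\zeta^{m-n}$. The minimal polynomials of these three matrices are $T^r-X_0$, $T^r-X_1$ and $T^r\pm X_\infty$, and the last sign can be adjusted by a scalar from $k_0$. So the bundle has labels $X_0,X_1,X_\infty$. By (a), its Brauer class is
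\begin{equation}\label{E:brline}
 \Bigl(\frac{X_0}{1-z}\Bigr)(X_1z)=(X_0)(z)+(X_1)(1-z).
\end{equation}

We assign labels as follows. On $E_a$ they are $A_1,A_2,A_3$, and on $E_b$ they are $B_1,B_2,B_3$, the $i$-th label standing at the intersection with $E_i$. On $E_i$ they are $A_i^{-1}$, $B_i^{-1}$, $A_iB_i$, at the intersections with $E_a$, $E_b$, $E_i'$. On each primed line we take the inverses of the labels of its mirror image. By \eqref{E:split} the construction applies to all ten lines. The two labels at each of the fifteen nodes are mutually inverse, so the ten bundles can be glued.

\smallskip
\emph{The curve $D$.} Choose $\epsilon\in H^1(\CC_0)$ with $\epsilon(\ell)=1$. The grading with label $y$ is an action of $\mu_r$ on $\g$. Over $D$, twist $\g$ by the $\mu_r$-torsor $\epsilon$, with the sign of the action chosen so that the resulting bundle has Brauer class $(y)\epsilon$. At the separating node joining $D$ to the lines, both fibres are $\g$ with the trivial action of $\mu_r$. Gluing them, we obtain a bundle $P_0$ on $\CC_0\otimes\kappa$.

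\smallskip
\emph{The lift.} The obstructions to deforming $P_0$ lie in $H^2$ of a coherent sheaf on a tame curve, so they vanish. By the existence theorem for tame stacks \cite[Appendix]{AV}, $P_0$ extends to a bundle on $\CC_O$. Let $P$ be its restriction to $C_F$.

The class \eqref{E:brline} vanishes at a $k_0$-point of a line which is not a node. Such a point lifts to an $R$-point of $\CC$, and so to a point $o\in C(k)$. Thus $P$ is split at $o$, and $\beta=0$. Now evaluate the Brauer class at the lifts of the points $z_\sigma$ from the proof of $1^\circ$. Since $(1-\tau')=0$, formula \eqref{E:value}, with $\eta$ in place of $\xi$, gives
\begin{equation}\label{E:xeta}
 x(a_1)\eta=(A_1)\eta,\qquad x(b_2)\eta=(B_2)\eta,\qquad x(\ell)\eta=(y)\eta .
\end{equation}
Substituting these relations into \eqref{E:omega} one after another, we find
\[
 \omega(P)=(A_1)(B_2)(y)\,\xi\,(\tau')\ \in H^5(\kappa)\subset H^5(F).
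\]
The iterated residue of this class in $\tau'$ and $y$ is $\pm(A_1)(B_2)\xi$. By Lemma~\ref{L:nonzero}, $\omega(P)$ has order $r$.

\smallskip
\emph{The topological type.} Since $P$ is split at $o$, its completed stalk there is $\Mat_r(F[[z]])$, where $z$ is now a local coordinate at $o$. Let $h$ be the diagonal matrix with $m$ entries $1$ and $r-m$ entries $0$. Denote by $\tilde\g_q\subset\Mat_r(F)$ the sum of the eigenspaces of $\operatorname{ad}h$ with eigenvalues at most $q$. As in \cite{Sh}, we make $o$ a Tyurin point, that is, we replace the stalk by
\[
 \Bigl\{\sum_{q\ge-1}L_qz^q\ \Big|\ L_q\in\tilde\g_q\Bigr\}=z^h\,\Mat_r(F[[z]])\,z^{-h}.
\]
The result is again an Azumaya algebra. Over $\overline F$ the underlying vector bundle is modified by $z^h$, so its degree drops by $m$. Thus $m=0,\dots,r-1$ give all types.

The generic fibre of the algebra has not changed, and hence neither has its Brauer class. By \eqref{E:value}, relations \eqref{E:xeta} still hold. So $\omega(P)$ is the same for all $m$.
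\end{proof}

\section{Relation to rationality}\label{S:rat}

Recall that a variety is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. Stably rational varieties are retract rational.

\begin{theorem}\label{T:main}
Let $r\ge2$, $d\in\Z/r$, and let $C$ have special reduction.
\begin{itemize}
\item[$1^\circ$] $M^d$ is not retract rational. In particular, it is not stably rational.
\item[$2^\circ$] The degree of every dominant rational map $\mathbb P^N\dashrightarrow M^d$, where $N=\dim M^d$, is divisible by $r$.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorems \ref{T:unram} and \ref{T:exist}, for some $F\supset k$ the class $\omega_M\in H^5_{\nr}(F(M^d)/F)$ has order $r$ modulo $H^5(F)$. Retract rationality is preserved by extension of the ground field, and all unramified classes of a retract rational $F$-variety come from $F$ \cite{Me}. This proves $1^\circ$.

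Let $f$ be a map as in $2^\circ$. By Theorem~\ref{T:unram}[\,$1^\circ$], the class $f^*\omega_M$ is unramified on $\mathbb P^N_F$. So it equals some $\omega_0\in H^5(F)$. Corestriction gives $(\deg f)(\omega_M-\omega_0)=0$, whence $r$ divides $\deg f$.
\end{proof}

If $r$ and $d$ are coprime, then $SU_C(r,d)$ is rational \cite{KS}, and it gives a parametrization of $M^d$ of degree $r^{2g}$. In this case the primes dividing the degrees of all parametrizations are exactly the prime divisors of $r$.

In the examples below, $r\ge2$ and $g\ge7$ are arbitrary.

\subsection{The case of a very general complex curve}
Take a special curve of genus $g$ over $\overline\Q$, and \'etale coordinates centred at it on a chart of the stack $\overline{\mathcal M}_g$. Substitute for these coordinates elements of $t\,\C[[t]]$ which are algebraically independent over $\overline\Q$. We obtain a curve with special reduction over $k=\overline{\C((t))}$, whose moduli point is the generic point of $\mathcal M_{g,\overline\Q}$.

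Both $k$ and $\C$ are algebraically closed and have the cardinality of the continuum. So every complex curve with generic moduli point is obtained from this one by an isomorphism of fields $k\cong\C$. The conclusions of Theorem~\ref{T:main} therefore hold for all complex curves of genus $g$ outside the countably many proper closed subvarieties of $\mathcal M_g$ defined over $\overline\Q$.

\subsection{The case of number fields}
Let $C$ be a curve over a number field whose geometric stable reduction at some place above a prime $l\nmid r$ is special. Theorem~\ref{T:main} applies with $K$ a finite extension of the completed maximal unramified extension of $\Q_l$. Any embedding of the number field into $\C$ extends to an isomorphism $k\cong\C$, so the conclusions hold for the complex curve $C$. The condition on the reduction is non-empty and $l$-adically open. Hence such curves are Zariski dense in $\mathcal M_g$.

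\subsection{The case of positive characteristic}
Let $k_0$ be algebraically closed of characteristic $l\nmid r$. Any smoothing over $k_0[[t]]$ of a special curve gives a curve over $\overline{k_0((t))}$ to which Theorem~\ref{T:main} applies.

\subsection{The case of Hitchin systems}
The phase space $T^*M^\circ$ of the $\PGL_r$ Hitchin system is birational to $M^d\times\mathbb A^N$. For all the curves above it is not stably rational either. In particular, no variant of the Ty\-u\-rin parameters can give birational Darboux coordinates on it.

\end{document}
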